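\documentclass[12pt,leqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Defi}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\numberwithin{equation}{section}
\counterwithin*{paragraph}{section}
\renewcommand{\theparagraph}{\Alph{paragraph}.}

\def\CC{\mathbb{C}}\def\FF{\mathbb{F}}\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}\def\ZZ{\mathbb{Z}}
\def\Dc{\mathcal{D}}\def\Hc{\mathcal{H}}\def\Lc{\mathcal{L}}
\def\Oc{\mathcal{O}}\def\Pc{\mathcal{P}}
\def\on{\operatorname}\def\ol{\overline}\def\wh{\widehat}\def\eps{\varepsilon}
\def\Br{{\rm Br}}\def\Conf{{\rm Conf}}\def\Gal{\on{Gal}}\def\sh{{\rm sh}}
\def\Ext{\on{Ext}}\def\End{\on{End}}\def\str{\on{str}}\def\gr{\on{gr}}
\def\bz{{\bf z}}
\def\pf{\noindent{\sl Proof: }}

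\title{Graded bialgebras and Frobenius traces.\\
Hurwitz spaces up to the square root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Dirichlet series which counts extensions of $\FF_q(t)$ with Galois group $G$,
where $|G|$ is prime to $q$ and the commutator subgroup of $G$ has prime power order. We
continue it meromorphically to half of the abscissa of its main pole, up to a shift of size
$O(1/\log q)$. So for large $q$ the number of extensions has a finite asymptotic expansion whose
error is nearly the square root of the main term. In particular, this holds for the
Cohen--Lenstra moments of all abelian $\ell$-groups, $\ell$ odd. The same theorem applies to
multiple Dirichlet series formed with characters of any order. The proof degenerates the
graded bialgebra attached to the problem and converts the result into a linear recurrence for
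traces of Frobenius by means of Hochschild homology.
\end{abstract}

\tableofcontents
\addtocounter{section}{-1}

\section{Introduction}

\paragraph{The main result.}
Kapranov and Schechtman \cite{KS1,KS2} describe perverse sheaves on the spaces of $0$-cycles on
the line with coefficients in a monoid $L$ in terms of $L$-graded bialgebras. For $L=\ZZ_+^r$
these spaces, and many of the sheaves, are defined over finite fields, where traces of Frobenius
count extensions of $\FF_q(t)$. The description by bialgebras rests on real cell decompositions,
which Frobenius does not respect. We show that the bialgebra nevertheless controls the analytic
continuation of the generating series of the traces.

Let $G$ be a finite group, $q$ a prime power coprime to $|G|$, and $K=\FF_q(t)$. Call a subset of
$G$ {\em rational} if it is stable under conjugation and under powers prime to $|G|$. Fix
disjoint rational subsets $c_1,\dots,c_r\subset G\setminus\{1\}$ and a rational subset
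$c_\infty\subset G$. Consider the continuous homomorphisms $\rho:\Gal(K^{\rm sep}/K)\to G$ for
which the image of inertia is generated by an element of $c_\infty$ at infinity, and by an
element of some $c_j$ at each ramified finite place. The finite branch locus of $\rho$ is a
$0$-cycle with coefficients in $L=\ZZ_+^r$. Its degree $\nu(\rho)\in L$ has as $j$th coordinate
the total degree of the places of type $c_j$. Put
\[
Z_G(x_1,\dots,x_r)\,=\,\frac1{|G|}\sum_\rho x^{\nu(\rho)} .
\]

\begin{thm}\label{thm:main}
Suppose that $[G,G]$ has prime power order. Then $Z_G$ extends to a meromorphic function on the
domain $\sum_j |c_j|\,|x_j|<q^{-1/2}$.
\end{thm}

The main poles of such series lie at $|x_j|=q^{-1}$, and $|x_j|=q^{-1/2}$ corresponds to square
root cancellation. The hypothesis holds for every extension of an abelian group by an
$\ell$-group, $\ell$ a prime. Examples are $S_3$, $A_4$, the dihedral groups of order $2\ell^k$
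and the groups of triangular matrices over finite fields.

Let $G\subset S_d$ be nontrivial, let ${\rm ind}(g)$ be $d$ minus the number of cycles of $g$,
and let $a$ be the least index of an element $g\ne1$. Let $N(n)$ be the number of surjections
$\Gal(K^{\rm sep}/K)\to G$ whose discriminant has degree $n$. The main term in Malle's
conjecture has order $q^{n/a}$, up to a power of $n$.

\begin{cor}\label{cor:malle}
If $[G,G]$ has prime power order, there are finitely many numbers $\alpha_i\in\CC^*$ and
polynomials $P_i$ such that
\[
N(n)\,=\,\sum_i P_i(n)\,\alpha_i^n\,+\,O\bigl((|G|\,q^{1/2})^{n/a}\bigr).
\]
\end{cor}

\paragraph{Second main result: class groups.}
Let $\ell$ be an odd prime and $\Delta$ a finite abelian $\ell$-group. For odd $n\geq3$ there are
$2(q^n-q^{n-1})$ fields $K(\sqrt f)$ with $f\in\FF_q[t]$ squarefree of degree $n$. Let
$M_\Delta(n)$ be the sum, over these fields, of the number of surjections from the class group of
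$\FF_q[t,\sqrt f]$ to $\Delta$.

\begin{thm}\label{thm:CL}
Let $q$ be prime to $2\ell$ and let $\eps>0$. There are finitely many $\alpha_i\in\CC^*$ and
polynomials $P_i$ such that for odd $n$
\[
M_\Delta(n)\,=\,2(q^n-q^{n-1})+\sum_i P_i(n)\,\alpha_i^n
+O\bigl((|\Delta|\,q^{1/2}+\eps)^n\bigr).
\]
If $q>|\Delta|^2$ and $\ell\nmid q-1$, one can take all $|\alpha_i|<q$.
\end{thm}

Both theorems come from one statement about Yetter--Drinfeld modules, Theorem \ref{thm:YD}.
For abelian $G$ it also gives the continuation of multiple Dirichlet series with characters of
arbitrary order (Theorem \ref{thm:MDS}).

\paragraph{Relation to earlier work.}
Ellenberg, Venkatesh and Westerland \cite{EVW} approached the Cohen--Lenstra moments through
homological stability of Hurwitz spaces. Landesman and Levy \cite{LL1,LL2} computed the stable
homology and obtained the main terms of $M_\Delta(n)$ and the order of growth in Malle's
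conjecture for large $q$. Ma \cite{Ma2} studies the optimal slope of stability and uses it to bound
secondary terms; see \cite{ES,Ma1} for vanishing lines and character sums. A stability theorem
says nothing beyond the first secondary term, and such terms do occur. For cubic extensions
there is one of order $X^{5/6}$, see \cite{BST,TT} over $\QQ$ and \cite{Zh} over $\FF_q(t)$. For
abelian $G$ the counting series are accessible by class field theory \cite{Wr}. We know of no
earlier result which accounts for all the terms down to an exponent close to $1/2$ for a
nontrivial Cohen--Lenstra moment. On the problem of continuing multiple Dirichlet series with
infinitely many functional equations see \cite{SW,PW}.

\paragraph{The main tool: cutoffs.}
The homology of Hurwitz spaces is the $\Ext$-algebra of a quantum shuffle algebra \cite{ETW,KS1}.
A class in $\Ext^i$ with $n$ branch points contributes at most $q^{(n+i)/2}$ to the count. So we
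have to understand the classes with $i>\mu n$, for a small $\mu>0$.

We first degenerate the shuffle algebra to an algebra in which these classes are governed by
finitely many skew polynomial generators. The generators need not survive the degeneration, and
Frobenius need not act on them. But local cohomology with respect to them does survive. It is a
bimodule, which we call a {\em cutoff}, and it is characterized by a growth condition. So it is
unique, and every automorphism acts on it. Frobenius is an automorphism of a larger algebra,
formed by configurations in an annulus, and we carry the cutoff over to that algebra. Nakayama's
lemma in twisted Hochschild homology then produces the denominator of the series.

Several ingredients have well known sources. Ordering periodic classes by slope is the chromatic
point of view, applied to homological stability by Randal-Williams \cite{RW}. Our degeneration is
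a finite version of the PBW theorems of Kharchenko and Ufer \cite{Kh,Uf}, arranged by slopes as
in \cite{Ne}. Reduction modulo a prime was used to simplify Nichols algebras over solvable groups
in \cite{HMV}. For Lefschetz formulas in Hochschild homology see \cite{Lu}.

\paragraph{Further directions.}
We do not determine the secondary $\alpha_i$ or the $P_i$. The results have content only when
$q$ is large compared to $G$, for instance $q>|\Delta|^2$ in Theorem \ref{thm:CL}. The hypothesis on
$[G,G]$ enters only through Proposition \ref{prop:YD-deg}. We do not know whether cutoffs exist for
all finite groups.

\paragraph{Plan of the paper.}
In \S\ref{sec:deg} we degenerate shuffle algebras. In \S\ref{sec:cut} we define cutoffs and give
three ways to construct them. In \S\ref{sec:tr} we show that a cutoff forces a recurrence for
traces. In \S\ref{sec:br} we apply this to braid groups and prove Theorem \ref{thm:YD}. The
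arithmetic statements are deduced in \S\ref{sec:ar}.

\section{Degenerations of shuffle algebras}\label{sec:deg}

\paragraph{Triangular alphabets.}
Let $k$ be a finite field of characteristic $\ell$. Let $Q$ be an abelian group with a
homomorphism $|\cdot|:Q\to\ZZ$, the {\em weight}, and a bicharacter $\chi:Q\times Q\to k^*$. We
apply $|\cdot|$ and $\chi$ to homogeneous elements through their degrees. Algebras in this section
are graded, finite-dimensional in each weight, and equal to $k$ in weights $\le0$.

We say that $S$ {\em degenerates} to $S'$ if $S'$ is obtained from $S$ by finitely many passages
to the associated graded algebra of a multiplicative $\ZZ$-filtration by graded subspaces, finite
in each weight. The {\em twisted product} of algebras $S_0,\dots,S_t$ is their tensor product with
multiplication
\[
(x_0\otimes\cdots\otimes x_t)(x'_0\otimes\cdots\otimes x'_t)
=\prod_{i>j}\chi(x_i,x'_j)\cdot x_0x'_0\otimes\cdots\otimes x_tx'_t .
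\]
Degenerations of the factors give a degeneration of the product. An algebra is {\em $m$-long} if
it is zero in weights $1,\dots,m$.

\begin{Defi}
A {\em triangular alphabet} is a set $I$ of letters with degrees in $Q$ of positive weight,
finitely many of each weight, together with a function $\theta:I\to\ZZ$ and a degree preserving
braiding $R$ on the span of $I$, such that
$R(a\otimes b)-\chi(a,b)\,b\otimes a$
is a linear combination of tensors $b'\otimes a'$ with
\[
|a'|=|a|,\quad |b'|=|b|,\quad \theta(a')+\theta(b')=\theta(a)+\theta(b),\quad \theta(b')<\theta(b).
\]
The alphabet is {\em diagonal} if these combinations are zero. In that case any $\theta$ will do.
\end{Defi}

The {\em shuffle algebra} $S(I)$ has the words in $I$ as a basis, and the product
$w*w'=\sum_\pi R_\pi(w\otimes w')$. Here $\pi$ runs over the shuffles and $R_\pi$ is the action of
the corresponding positive braid.

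\paragraph{Cutting words at their peaks.}
Extend $\theta$ to words additively. The {\em slope} of a nonempty word $w$ is $\theta(w)/|w|$.
Call $w$ {\em stable} if all its nonempty proper prefixes have smaller slope. Fix $m$, and let
$s_1>\dots>s_t$ be the slopes of the nonempty words of weight $\le m$. Let $I_j$ be the set of
stable words of slope $s_j$, regarded as a diagonal alphabet with bicharacter $\chi$.

\begin{lem}\label{lem:peaks}
The algebra $S(I)$ degenerates to a twisted product of algebras
$C_0,S(I_1),C_1,\dots,S(I_t),C_t$ in which all $C_j$ are $m$-long.
\end{lem}

\pf For a word $w$ let $\varphi_j(w)$ be the maximum of $\theta(u)-s_j|u|$ over the prefixes $u$ of
$w$. Call the prefixes attaining it the {\em $j$-peaks}, and let $\psi_j(w)+1$ be their number. If
$i<j$, no $i$-peak is longer than a $j$-peak. Cutting $w$ at all the peaks we get
\begin{equation}\label{eq:cut}
w=v_0\,u_1\,v_1\cdots u_t\,v_t .
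\end{equation}
Here $u_j$ is a word of length $\psi_j(w)$ in the alphabet $I_j$. All nonempty prefixes of $v_j$
have slope $<s_j$, and all its nonempty suffixes have slope $>s_{j+1}$, where $s_0=+\infty$ and
$s_{t+1}=-\infty$. Conversely, in any such concatenation the nonempty suffixes of the part before
$u_j$ have slope $>s_j$, and the nonempty prefixes of the part after $u_j$ have slope $<s_j$. So it
has exactly the indicated peaks. Let $C_j$ be the span of the possible $v_j$. Then \eqref{eq:cut}
identifies $S(I)$, as a vector space, with the required tensor product. A nonempty $v_j$ has
slope strictly between $s_{j+1}$ and $s_j$, hence weight $>m$.

Expand $R_\pi(w\otimes w')$ by choosing one term of $R$ at each crossing, and let $w''$ be one of the
resulting words. A prefix $u''$ of $w''$ is carried by the strands of a prefix $u$ of $w$ and of a
prefix $u'$ of $w'$. Crossings among these strands preserve the sum of $\theta$. The only other
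crossings they meet are those where a strand of $u'$ moves left past a strand of $w$ outside $u$.
Therefore
\begin{equation}\label{eq:prefix}
|u''|=|u|+|u'|,\qquad \theta(u'')\le\theta(u)+\theta(u'),
\end{equation}
with equality if and only if the diagonal term was chosen at all the latter crossings.
In particular $\theta(w'')=\theta(w)+\theta(w')$.

By \eqref{eq:prefix} each $C_j$ is a subalgebra, and
$\varphi_j(w'')\le\varphi_j(w)+\varphi_j(w')$. If equality holds here, the $j$-peaks of $w''$ form a
chain in the product of the ordered sets of $j$-peaks of $w$ and $w'$. So
$\psi_j(w'')\le\psi_j(w)+\psi_j(w')$, with equality if and only if the chain is maximal.

Pass to the associated graded algebra first for $\sum\varphi_j$ (multiplied by a common
denominator) and then for $\sum\psi_j$. A term survives if and only if for each $j$ there is a
maximal chain of pairs of $j$-peaks which $\pi$ makes into prefixes, with equality in
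\eqref{eq:prefix}. This means that $\pi$ shuffles each $v_j$ with $v'_j$ arbitrarily, that it
interleaves the $I_j$-letters of $u_j$ and $u'_j$ as blocks, and that the diagonal term is chosen at
every crossing except those of $v_j$ with $v'_j$. For such $\pi$ compute $R_\pi$ by first moving the
blocks and then shuffling each $v_j$ with $v'_j$. The sum of the surviving terms is then the
twisted product. \qed

\begin{prop}\label{prop:deg}
For any triangular alphabet and any $m$, the algebra $S(I)$ degenerates to a finite twisted
product of $m$-long algebras and algebras of the form $k[y]/(y^N)$.
\end{prop}

\pf By Lemma \ref{lem:peaks} we can assume $I$ diagonal. We use lexicographic induction on the
numbers of letters of weights $1,\dots,m$. If they all vanish, $S(I)$ is $m$-long. Otherwise let $a$
be a letter of least weight, and apply the lemma with $\theta$ the indicator function of $a$. Then
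$I_1=\{a\}$. Each other $I_j$ has no letters of weight $<|a|$, and fewer letters of weight $|a|$
than $I$. So induction applies to it.

The algebra $S(\{a\})$ has a basis $a^{(n)}$ with $a^{(i)}a^{(j)}=\binom{i+j}{i}_\zeta a^{(i+j)}$,
where $\zeta=\chi(a,a)$. Let $e$ be the order of $\zeta$. By Lucas' theorem for Gaussian binomial
coefficients, this algebra is the tensor product of $k[y]/(y^e)$, $y=a^{(1)}$, and of the
$k[y_i]/(y_i^\ell)$, $y_i=a^{(e\ell^i)}$, $i\ge0$. The bicharacter is trivial between different
factors, and all but finitely many of the factors combine into one $m$-long algebra. \qed

\paragraph{Yetter--Drinfeld modules.}
Let $L=\ZZ_+^r$ and $|\nu|=\sum\nu_j$. By a {\em Yetter--Drinfeld module} we mean a sum
$W=\bigoplus_{\gamma\in L\setminus0}W_\gamma$ of finite-dimensional $G$-modules, each with a
$G$-grading such that $h\in G$ takes degree $g$ to degree $hgh^{-1}$. Its braiding is
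$R(v\otimes w)=gw\otimes v$ for $v$ of degree $g$. Let $S_W$ be the shuffle algebra of the graded dual
$W^*$ with the braiding $-R^t$. It is graded by pairs $(\nu,n)\in\ZZ^r\times\ZZ$, where $n$ is the
length of a word, and the weight is $|\nu|$.

\begin{prop}\label{prop:YD-deg}
Suppose that $[G,G]$ is an $\ell$-group and that $y^{|G|}-1$ splits over $k$. Then the conclusion of
Proposition \ref{prop:deg} holds for $S_W$, for every Yetter--Drinfeld module $W$ over $k$.
\end{prop}

\pf The Sylow $\ell$-subgroup $P\subset G$ is normal, and $T=G/P$ is abelian. The kernel $J$ of
$kG\to kT$ is a nilpotent Hopf ideal. The coaction $\delta:W\to kG\otimes W$ satisfies
$\delta(hw)=h_{(1)}w_{(-1)}\mathrm{S}(h_{(3)})\otimes h_{(2)}w_{(0)}$ for $h\in kG$, where $\mathrm S$ is
the antipode. So $\delta(J^iW)\subset\sum_jJ^j\otimes J^{i-j}W$, and
\[
R(J^iW\otimes J^{i'}W)\,\subset\,\sum_{0\le j\le i}J^{i'+j}W\otimes J^{i-j}W .
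\]
Thus $R$ induces a braiding on $\gr W$, and $S_W$ degenerates to the corresponding shuffle algebra.
The term $j=0$ is the braiding of $\gr W$ as a Yetter--Drinfeld module over $T$. Choose a basis of
$\gr W$ consisting of $T$-eigenvectors homogeneous for all the gradings, and put $\theta=-i$ on
$\gr^iW$. We get a triangular alphabet with $Q=\ZZ^r\times\ZZ\times T\times\on{Hom}(T,k^*)$.
Transposing $R$ preserves triangularity, with the same $\theta$ and the transposed bicharacter.
Changing the sign of $R$ multiplies the bicharacter by $(-1)^{nn'}$. \qed

\section{Cutoffs}\label{sec:cut}

\paragraph{Small complexes.}
Let $\Lambda$ be an abelian group with two homomorphisms to $\ZZ$, the {\em weight} $|g|$ and the
{\em length} $n(g)$. The main example is $\Lambda=\ZZ^r\times\ZZ$ as above. All complexes,
dg-algebras and modules are $\Lambda$-graded, and $d$ denotes homological degree. Tensor products
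are derived, and we work in the stable $\infty$-categories of modules. Subscripts as in $A_0$ or
$X_{\ge w}$ refer to the weight.

Fix $\mu>0$. The {\em level} of a class of degree $(g,d)$ is $n(g)-d-\mu|g|$. A complex over a field
is {\em small} if, for each $c\in\RR$, its homology in levels $\ge c$ has finite total dimension.
Tensor products of small complexes over the field are small.

A dg-algebra $A$ is {\em admissible} if its weights are $\ge0$, its homology is finite-dimensional in
each weight, $H(A_0)$ is a separable algebra situated in $d=n=0$, and $A_0\otimes_AA_0$ is small.

\begin{lem}\label{lem:small}
Let $A$ be admissible, $X$ a right module and $Y$ a small left module.

(a) If $X$ is small, so is $X\otimes_AY$. Its top level is at most the sum of the top levels of $X$,
$Y$ and $A_0\otimes_AA_0$.

(b) If the weights of $X$ are bounded below and $X\otimes_AA_0$ is small, then $X\otimes_AY$ is small.

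\noindent The same holds with left and right exchanged.
\end{lem}

\pf For (a), filter the bar complex by the total weight of the entries from $A$. The associated
graded complex is $X\otimes_{A_0}(A_0\otimes_AA_0)\otimes_{A_0}Y$. For (b), filter by the total weight
of the entries from $X$ and $A$, which gives $(X\otimes_AA_0)\otimes_{A_0}Y$. Both filtrations are
increasing, exhaustive and bounded below. \qed

\paragraph{Definition and uniqueness.}
\begin{Defi}
A {\em cutoff} of an admissible algebra $A$ is a morphism of bimodules $\Gamma\to A$ such that
$\Gamma$ is small and the cone $\Theta$ satisfies $\Theta\otimes_AA_0=0=A_0\otimes_A\Theta$.
\end{Defi}

\begin{ex}
Let $A=k[Y]$ with $Y$ of positive weight. If $Y$ has negative level, then $\Gamma=A$ is a cutoff. If
$Y$ has positive level, a cutoff is given by $\Theta=k[Y^{\pm1}]$, and the homology of $\Gamma$ is
spanned by the negative powers of $Y$.
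\end{ex}

\begin{prop}\label{prop:unique}
(a) If $\Gamma$ is a cutoff, then $\Theta\otimes_AX=0$ for every small left module $X$, and
similarly for right modules.

(b) Any two cutoffs of $A$ are isomorphic over $A$.
\end{prop}

\pf (a) This is true for modules concentrated in one weight. So $\Theta\otimes_AX_{\ge w}$ does not
depend on $w$. In a fixed degree $g$ and for $w>|g|$ it equals $(\Gamma\otimes_AX_{\ge w})[1]$. The top
level of $X_{\ge w}$ tends to $-\infty$ as $w\to\infty$, since $X$ is small. So Lemma
\ref{lem:small}(a) shows that $\Theta\otimes_AX_{\ge w}=0$. Finally, $X$ is the union of the
$X_{\ge w}$.

(b) By (a), both arrows $\Gamma\leftarrow\Gamma\otimes_A\Gamma'\to\Gamma'$ are isomorphisms. \qed

\paragraph{Three constructions.}
\begin{prop}[Localization]\label{prop:ore}
Let $A$ be admissible with $A_0=k$. Let $Y_1,\dots,Y_s\in H(A)$ be homogeneous of positive weight
and positive level. Suppose that $H(A)$ has a basis of the form $Y_1^{a_1}\cdots Y_s^{a_s}b$, where
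$a_i\ge0$ and $b$ runs over a homogeneous basis of a small subspace containing $1$. Suppose also
that the $Y_i$ commute, up to nonzero scalars, with each other and with each $b$. Then $A$ has a
cutoff.
\end{prop}

\pf The powers of $Y_i$ form an Ore set. So there is a morphism of dg-algebras $A\to A[Y_i^{-1}]$
which induces the Ore localization on homology \cite[\S5]{BCL}; the extra grading makes no
difference. Tensoring with $A[Y_i^{-1}]$, on either side, inverts $Y_i$ on homology. In particular,
it kills $k$. Let $\Gamma_i$ be the fiber of $A\to A[Y_i^{-1}]$, and put
$\Gamma=\Gamma_1\otimes_A\cdots\otimes_A\Gamma_s$. Then $\Gamma\otimes_Ak=k=k\otimes_A\Gamma$. If $Y_i$
acts injectively on $H(X)$, then $H(\Gamma_i\otimes_AX)$ is a shift of $H(X)[Y_i^{-1}]/H(X)$. So by
induction $H(\Gamma)$ has, up to a shift, the basis $Y_1^{a_1}\cdots Y_s^{a_s}b$ with all $a_i<0$.
Hence $\Gamma$ is small. \qed

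\vskip .2cm

The other two constructions share the following step.

\begin{lem}\label{lem:bous}
Let $\Gamma\to E$ be a cutoff with cone $\Theta$. Let $U$ be a colimit preserving functor from a
presentable stable $\infty$-category $\Dc$ to left $E$-modules, with a left adjoint $U'$. Suppose
that $UU'$ takes each grading shift of $\Gamma$ to a direct sum of small modules. Then every
$X\in\Dc$ receives a morphism $X'\to X$ such that both arrows
\[
UX'\longleftarrow\Gamma\otimes_EUX'\longrightarrow\Gamma\otimes_EUX
\]
are isomorphisms.
\end{lem}

\pf Consider the localizing subcategory of $\Dc$ generated by the images under $U'$ of the shifts of
$\Gamma$. There is a triangle $X'\to X\to X''$ with $X'$ in this subcategory and $X''$ in its right
orthogonal. By Proposition \ref{prop:unique}(a), $\Theta\otimes_EUX'=0$. This gives the first
isomorphism. By adjunction, $Y=UX''$ is right orthogonal to the shifts of $\Gamma$. The module
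$\Gamma\otimes_EY$ is built from these shifts, so the morphism $\Gamma\otimes_EY\to Y$ is zero. After
tensoring with $\Gamma$ it becomes an isomorphism, because $\Gamma\otimes_E\Theta=0$. So
$\Gamma\otimes_EY=0$, which gives the second isomorphism. \qed

\begin{prop}[Deformation]\label{prop:def}
Let $\Oc$ be a complete discrete valuation ring with residue field $k$. Let $A$ be a dg-algebra over
$\Oc$ with weights $\ge0$, free of finite rank in each weight, and with $A_0=\Oc$. If
$\ol A=k\otimes_\Oc A$ is admissible and has a cutoff, then the same is true for the generic fiber of
$A$.
\end{prop}

\pf Let $\ol\Gamma$ be the cutoff of $\ol A$. Apply Lemma \ref{lem:bous} to the category of
$A$-bimodules and the functor $UX=k\otimes_\Oc X=R\on{Hom}_\Oc(k,X)[1]$ to left $\ol A$-modules. Its
left adjoint is $Y\mapsto Y[-1]\otimes_\Oc A$. The module $UU'\ol\Gamma$ is a sum of shifts of the small
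module $k\otimes_\Oc\ol\Gamma$. Taking $X=A$ we get a bimodule $\Gamma'\to A$ whose reduction is
$\ol\Gamma\to\ol A$; note that the arrows in the lemma respect the right action as well.

Let $\Gamma$ be the derived completion of $\Gamma'$, taken in each degree $g$. It has the same
reduction, and it maps to $A$ since $A$ is complete. Each $H_d(\Gamma_g)$ is a derived complete
module whose quotient by the maximal ideal embeds in $H_d(\ol\Gamma_g)$. So it is generated by
$\dim H_d(\ol\Gamma_g)$ elements. Thus $\Gamma$ is small over $\Oc$, in the sense that its homology
above each level is finitely generated. The same holds for $\Oc\otimes_A\Oc$. By the proof of Lemma
\ref{lem:small}(a), the cones of $\Gamma\otimes_A\Oc\to\Oc$ and $\Oc\otimes_A\Gamma\to\Oc$ have finitely
generated homology in each degree. Their reductions vanish, so they vanish. It remains to tensor
with the fraction field. \qed

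\begin{prop}[Extension]\label{prop:ext}
Let $E\to A$ be a morphism of admissible algebras, with $E_0=k$, such that $A\otimes_Ek$ and
$k\otimes_EA$ are small. If $E$ has a cutoff, so does $A$.
\end{prop}

\pf Let $\Gamma\to E$ be the cutoff and $\Theta$ its cone. Apply Lemma \ref{lem:bous} to the
restriction functor from $A$-bimodules to left $E$-modules. Here
$UU'\Gamma=(A\otimes_E\Gamma)\otimes_kA$, and $A\otimes_E\Gamma$ is small by Lemma \ref{lem:small}(b). We
get a morphism of $A$-bimodules $\Gamma_A\to A$, with cone $\Theta_A$, such that
$\Gamma_A\simeq\Gamma\otimes_EA$ and $\Theta_A\simeq\Theta\otimes_EA$ as $(E,A)$-bimodules. So $\Gamma_A$ is
small and $\Theta_A\otimes_AA_0=\Theta\otimes_EA_0=0$. Further, $A_0\otimes_A\Theta_A$ is the realization
of the relative bar construction with terms
\[
(A_0\otimes_EA\otimes_E\cdots\otimes_EA)\otimes_E\Theta\otimes_EA .
\]
The module in parentheses is small by Lemma \ref{lem:small}(b). So each term vanishes by
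Proposition \ref{prop:unique}(a). \qed

\section{Cutoffs and traces of automorphisms}\label{sec:tr}

\paragraph{The statement.}
In this section the base field is $\CC$ and $\Lambda=\ZZ^r\times\ZZ$. Let $A$ be an admissible algebra.
Let $N$ be a right module with finite-dimensional homology in each weight, such that
$N\otimes_AA_0$ is small. We assume that $A$ and $N$ are supported in degrees $(\nu,n)$ with $\nu\in L$.
Let $F$ be an automorphism of the pair $(A,N)$, and let $e\in H(A_0)$ be an idempotent fixed by $F$. Put
\[
Z(x)=\sum_{\nu,n,d}(-1)^d\on{tr}\bigl(F\,|\,H_d(N_{\nu,n})e\bigr)\,x^\nu,\qquad
b_\nu=\sum_{n,d}\dim H_d(N_{\nu,n}).
\]

\begin{thm}\label{thm:trace}
Suppose that $A$ has a cutoff, and that the eigenvalues of $F$ on $H_d(N_{\nu,n})$ have modulus
$\le q^{(n-d)/2}$, for some $q>1$. Then there are a polynomial $p(x)$ with $p(0)=1$, a finite set
$B\subset L$ and a constant $C$ such that the coefficient of $x^\nu$ in $p(x)Z(x)$ has modulus at most
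$C\,q^{\mu|\nu|/2}\sum_{\beta\in B}b_{\nu-\beta}$.
\end{thm}

The proof takes the rest of the section.

\paragraph{Grading by eigenvalues.}
Twisting the cutoff $\Gamma$ by $F$ on both sides gives another cutoff. So by Proposition
\ref{prop:unique}(b) we can make $\Gamma\to A$ equivariant. An action of $\ZZ$ requires no further
coherence.

Consider complexes of $\CC[F^{\pm1}]$-modules whose homology is locally finite, with the tensor product
over $\CC$. Such a complex is canonically the direct sum of its components supported at the points
$\lambda\in\CC^*$. The product of components supported at $\lambda$ and $\lambda'$ is supported at
$\lambda\lambda'$. So this decomposition is a monoidal functor to $\CC^*$-graded complexes. Applying it,
we can assume that $A$, $N$ and $\Gamma\to A$ are graded by $\tilde\Lambda=\CC^*\times\Lambda$, the first
factor recording the generalized eigenvalue of $F$. We write $\tilde\Lambda$ additively. The class $e$
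has degree $0$.

Let $\Pc$ be the monoid algebra of $\CC^*\times L\times\ZZ\subset\tilde\Lambda$, with basis $t^g$. Let
$\Pc_+$ be the ideal spanned by the $t^g$ of positive weight. Let ${\rm eu}(g)$ be the Euler
characteristic of $H(N_g)e$. The substitution $t^{(\lambda,\nu,n)}\mapsto\lambda x^\nu$ takes
$\tilde Z=\sum_g{\rm eu}(g)t^g$ to $Z$. So Theorem \ref{thm:trace} follows from the next statement,
by estimating each remaining term trivially.

\begin{prop}\label{prop:rec}
There are $p\in1+\Pc_+$ and $c\in\RR$ such that the coefficient of $t^{(\lambda,\nu,n)}$ in $p\tilde Z$
vanishes whenever $2\log_q|\lambda|>\mu|\nu|+c$.
\end{prop}

\paragraph{Construction of $p$.}
For a bimodule $X$, make $X\otimes\Pc$ a bimodule with the usual right action and the left action
$a(x\otimes f)=ax\otimes t^{\deg a}f$. Let $C(X)$ be the part of the Hochschild complex
$C_\bullet(A,X\otimes\Pc)$ spanned over $\Pc$ by the tensors $x\otimes a_1\otimes\cdots\otimes a_j$ of total
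degree $0\in\tilde\Lambda$.

Filter $C(X)$ by the total weight of the $a_i$. The associated graded complex is the part of degree $0$ of
\[
(X\otimes\Pc)\otimes_{A_0\otimes A_0^{\rm op}}(A_0\otimes_AA_0).
\]
By separability, its homology is a direct summand of the free $\Pc$-module on the part of degree $0$ of
$H(X)\otimes H(A_0\otimes_AA_0)$. In degree $0$ the level equals $-d$. So for $X=\Gamma$ this free module has
finite rank in each homological degree and vanishes for $d\ll0$. The same is true for $X=A$, since only
weight $0$ contributes. Hence $C(\Theta)$ is quasi-isomorphic to a bounded below complex of finitely
generated projective $\Pc$-modules.

Modulo $\Pc_+$ the left action of $A$ factors through $A_0$. So the reduction of $C(\Theta)$ is computed by
a Hochschild complex of $A_0$ with coefficients in $(\Theta\otimes_AA_0)\otimes\Pc/\Pc_+$, which is zero. By
Nakayama's lemma, $C(\Theta)$ becomes acyclic after inverting $1+\Pc_+$. Thus there are $p=\sum p_bt^b$ in
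$1+\Pc_+$ and a cycle $\eta\in C(\Gamma)$ whose image in $C(A)$ is homologous to $pe$.

\paragraph{Proof of Proposition \ref{prop:rec}.}
Fix $g_0=(\lambda,\nu,n)$. Regard $A$ as a category with the set of objects $\tilde\Lambda$ and morphisms
$A_{g'-g}$ from $g$ to $g'$. Read a tensor $t^b\,x\otimes a_1\otimes\cdots\otimes a_j$ as a loop starting at
$g_0-b$. Then the differential of $C(X)$ becomes the ordinary Hochschild differential of this category.
The cycle $\eta$ and the homology between its image and $pe$ are finite sums. So all the loops involved stay
in $g_0+\Sigma$, for a finite set $\Sigma$ independent of $g_0$. Put
\[
A_\Sigma=\bigoplus_{s,s'\in\Sigma}A_{s'-s},\quad
\Gamma_\Sigma=\bigoplus_{s,s'\in\Sigma}\Gamma_{s'-s},\quad
M=\bigoplus_{s\in\Sigma}N_{g_0+s},\quad
M'=\bigoplus_{s\in\Sigma}(N\otimes_A\Gamma)_{g_0+s}.
\]
The right $A_\Sigma$-module $M$ has finite-dimensional homology. So the supertrace is defined, and we have
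maps
\[
HH_0(A_\Sigma,\Gamma_\Sigma)\to HH_0(A_\Sigma,A_\Sigma)\to HH_0(A_\Sigma,\End_\CC M)\to\CC .
\]
They take $\eta$ to $\sum_bp_b\,{\rm eu}(g_0-b)$, which is the coefficient of $t^{g_0}$ in $p\tilde Z$. So this
coefficient vanishes if the morphism of bimodules $\Gamma_\Sigma\to\End_\CC M$ is zero. That morphism is
adjoint to the morphism of right modules $M\otimes_{A_\Sigma}\Gamma_\Sigma\to M$, which factors through $M'$. It
therefore suffices to show that every morphism $M'\to M$ is zero.

Below, $c_1,c_2,c_3$ are constants independent of $g_0$. By the bound on the eigenvalues, $H_d(M)=0$ for
$d>n-2\log_q|\lambda|+c_1$. By Lemma \ref{lem:small}(b), $N\otimes_A\Gamma$ is small. So $H_d(M')=0$ for
$d<n-\mu|\nu|-c_2$. Finally, $A_\Sigma$ has finite-dimensional homology, its part of weight $0$ is
semisimple, and a chain of composable elements of positive weight has length $<|\Sigma|$. So the reduced bar
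resolution of $M'$ relative to the part of weight $0$ is finite. It builds $M'$ from projective modules with
generators in degrees $d\ge n-\mu|\nu|-c_3$. Hence there are no nonzero morphisms $M'\to M$ once
$2\log_q|\lambda|>\mu|\nu|+c_1+c_3$. This proves Proposition \ref{prop:rec} and Theorem \ref{thm:trace}. \qed

\section{Braids in a disc and in an annulus}\label{sec:br}

\paragraph{The disc algebra.}
Let $W$ be a Yetter--Drinfeld module over $\CC$ and $h(x)=\sum_\gamma\dim W_\gamma\,x^\gamma$. Let $\Br_n$ be
the braid group, with generators $\tau_1,\dots,\tau_{n-1}$. We write $C_\bullet$ for normalized group chains.
Juxtaposition of braids and the Eilenberg--Zilber map make
\[
E=\bigoplus_{n\ge0}C_\bullet(\Br_n,W^{\otimes n})
\]
a dg-algebra graded by $\ZZ^r\times\ZZ$.

For an Artin group of finite type with standard generators $\Pi$, the Salvetti complex \cite{Sal,DS} is a
free resolution of $\ZZ$ with one generator of degree $|J|$ for each $J\subset\Pi$. It is compatible with
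products and with the inclusions of the parabolic subgroups $\langle J\rangle$. Two compatible systems of
resolutions both receive a map from their tensor product. So we can use it in place of the bar resolution,
with two consequences.

\begin{itemize}
\item[(S1)] For any module $M$, the total complex of the cube $J\mapsto C_\bullet(\langle J\rangle,M)$ is
quasi-isomorphic to $M$ placed in degree $|\Pi|$.
\item[(S2)] For $\Br_n$ the differential of the Salvetti complex is the signed sum over unshuffles. So $E$ is
quasi-isomorphic, as an algebra, to the cobar construction $\Omega(S_W)$ of the coalgebra dual to $S_W$,
cf.\ \cite{ETW,KS1}. Here $\Ext^i_{S_W}(\CC,\CC)$ in degree $(\nu,n)$ is placed in homological degree $d=n-i$,
so its level is $i-\mu|\nu|$.
\end{itemize}
For any algebra $S$ over $k$ graded in this way, $k\otimes_{\Omega(S)}k=S^*$ lies in $d=n$. So $\Omega(S)$ is
admissible.

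\begin{thm}\label{thm:E}
Suppose that $[G,G]$ is an $\ell$-group.

(a) The algebra $E$ has a cutoff for every irrational $\mu>0$.

(b) If $\varrho\in\RR_{>0}^r$ and $h(\varrho)<1$, then $\sum_{\nu,n,d}\dim H_d(E_{\nu,n})\,\varrho^\nu<\infty$.

(c) If $W$ lies in weight $1$, then for each $\eps>0$ there is $C$ such that
$\dim H_d(\Br_n,W^{\otimes n})\le Cn^C(\dim W+\eps)^d$ for all $n\geq 1$ and all $d$.
\end{thm}

\pf By Brauer's theorem $W$ is defined over the field of $|G|$th roots of unity. Choose a $G$-stable graded
lattice over the completion $\Oc$ of its ring of integers at a prime above $\ell$. Let $\ol W$ be the reduction,
over the residue field $k$. By Proposition \ref{prop:YD-deg}, $S_{\ol W}$ degenerates to a finite twisted
product $S'$ of algebras $k[y]/(y^N)$ and $m$-long algebras, where $m$ is at our disposal.

The $\Ext$-algebra of a twisted product is a twisted product of the $\Ext$-algebras \cite{BO}. For
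$k[y]/(y^N)$, $N\ge2$, it is free of rank $2$ over a central polynomial ring $k[Y]$, with $Y\in\Ext^2$ of weight
$N|y|$. For an $m$-long algebra, $\Ext^i$ lies in weights $\ge(m+1)i$.

(a) Take $m+1>1/\mu$. Then the $\Ext$-algebras of the long factors are small. No $Y$ has level $0$, since $\mu$ is
irrational. So Proposition \ref{prop:ore}, applied to those $Y$ which have positive level, gives a cutoff of
$\Omega(S')$.

Cutoffs are preserved by extension of the base field. The Rees algebra of a filtered algebra $S$ is an algebra
over $k[[z]]$ with special fiber $\gr S$ and generic fiber $S\otimes k((z))$. Applying Proposition
\ref{prop:def} to each step of the degeneration, we get a cutoff of $\Omega(S_{\ol W})$ over an iterated Laurent
series field $k'$. There is a complete discrete valuation ring $\Oc'\supset\Oc$ with residue field $k'$. One more
application of Proposition \ref{prop:def} gives a cutoff of $\Omega(S_W)$ over the fraction field of $\Oc'$. This
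field has the cardinality of the continuum. So it embeds in $\CC$ over the field of definition of $W$.

(b), (c) Dimensions of $\Ext$ can only grow under reduction and degeneration. So it is enough to bound them for
$S'$. The Hilbert series of $S'$ is $1/(1-h)$, which converges at $\varrho$. For large $m$ its terms of weight
$>m$ add up to less than $1$. Then the generating series of the bar complex of each long factor converges at
$\varrho$. Also $\varrho^\gamma<1$ whenever $W_\gamma\ne0$, so the series of the other factors converge. This
proves (b).

In (c) take $\varrho_j=(\dim W+\eps/2)^{-1}$. In weight $n'$ the long factors together have
$O((\dim W+\eps/2)^{n'})$ classes, all with $d\ge n'm/(m+1)$. In weights $\le n$ the other factors have
polynomially many classes, all with $d\ge0$. For large $m$ this gives (c). \qed

\paragraph{The annulus algebra.}
Let $\Br_{1,n}$ be the group of braids on strands $0,\dots,n$ whose permutation fixes $0$. It is the Artin group
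of type $B_n$, with generators $y_1=\tau_0^2,\tau_1,\dots,\tau_{n-1}$. In $\Br_n$ put $y_1=1$, and in both groups
put $y_{j+1}=\tau_jy_j\tau_j$. Replacing the strand $0$ by a cable gives homomorphisms
\[
\sh_a:\Br_{1,n}\to\Br_{1,a+n},\quad \sh_a:\Br_{1,n}\to\Br_{a+n},\qquad
y_j\mapsto y_{a+j},\quad\tau_j\mapsto\tau_{a+j}.
\]
Their images commute with $\Br_{1,a}$ and $\Br_a$ respectively. So we get associative products
$\Br_{1,a}\times\Br_{1,n}\to\Br_{1,a+n}$ and $\Br_a\times\Br_{1,n}\to\Br_{a+n}$.

Let $D\subset\prod_{a\ge0}\End(W^{\otimes a})$ be the algebra generated by the action of $G$ and the projectors to
the components of given total $G$-degree. It is a quotient of the Drinfeld double of $G$, hence semisimple. Let
$U_n$ be the space of families of operators $(W^{\otimes a}\to W^{\otimes(a+n)})_{a\ge0}$ spanned by
\[
v\longmapsto\delta(v)\otimes w,\qquad\delta\in D,\quad w\in W^{\otimes n}.
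\]
The braid $y_{a+1}$ acts by the double braiding of $W^{\otimes a}$ with $W$. On $W^{\otimes a}\otimes W_\gamma$ this
is given by an element of $D\otimes\End W_\gamma$ independent of $a$. So $\Br_{1,n}$ acts on $U_n$ through the
$\sh_a$. In each degree this action factors through a finite group, as does that on $W^{\otimes n}$. Indeed,
braids permute a basis of any tensor power of the regular module of the double.

Composition of operators, the left factor acting first, gives equivariant products $U_a\otimes U_n\to U_{a+n}$.
Evaluation gives equivariant maps $W^{\otimes a}\otimes U_n\to W^{\otimes(a+n)}$. Thus
\[
A=\bigoplus_{n\ge0}C_\bullet(\Br_{1,n},U_n)
\]
is a dg-algebra with $A_0=D^{\rm op}$, and the complex $E$ is a right $A$-module, which we denote $N$. The
inclusions $\Br_n\subset\Br_{1,n}$ and $W^{\otimes n}\subset U_n$ give a morphism $E\to A$. As an $E$-module, $N$ is
free of rank one.

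\begin{prop}\label{prop:A}
The algebra $A$ is admissible, and $N\otimes_AA_0$ is small. If $E$ has a cutoff, so does $A$.
\end{prop}

\pf In length $n$, the bar complex of $A\otimes_E\CC$ is quasi-isomorphic to the total complex of the cube formed by
the chains of the subgroups $\Br_{1,a}\times\Br_{n_1}\times\cdots\times\Br_{n_j}\subset\Br_{1,n}$. The
coefficients are $U_a\otimes W^{\otimes(n-a)}=U_n$. These subgroups are all the parabolic ones. So by (S1) the
homology of $A\otimes_E\CC$ lies in $d=n$.

For $\CC\otimes_EA$ we get the subgroups generated by the subsets of $\{\tau_1,\dots,\tau_{n-1},y_n\}$. They are the
images of the parabolic subgroups under the automorphism $\tau_j\mapsto\tau_{n-j}$, $y_1\mapsto y_n^{-1}$, induced
by the inversion of $\CC^*$. The coefficients are again $U_n$: the product
$W^{\otimes(n-a)}\otimes U_a\to U_n$ is onto, since the double is a Hopf algebra with bijective antipode, and both
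sides have the graded dimension of $D\otimes W^{\otimes n}$. So the homology again lies in $d=n$, and both
complexes are small.

Now let $X=A_0$ or $X=N$. In both cases $X\otimes_E\CC$ lies in $d=n$. We have a triangle
\[
X\otimes_A(A\otimes_E\CC)_{\ge1}\longrightarrow X\otimes_E\CC\longrightarrow X\otimes_AA_0 .
\]
The module $(A\otimes_E\CC)_{\ge1}$ is filtered by $A_0$-modules of positive weight lying in $d=n$. By induction on
the weight, $X\otimes_AA_0$ lies in $d\ge n$. So it is small. The last claim follows from Proposition
\ref{prop:ext}. \qed

\paragraph{The Galois action.}
Let $\Conf_n$ be the space of monic squarefree polynomials of degree $n$. We use the following theorem of Ihara and
Matsumoto \cite{IM}, which realizes the formulas of Drinfeld \cite{Dr}. The tangential base point with roots
$(0,\,t_1\cdots t_{n-1},\,t_2\cdots t_{n-1},\dots,t_{n-1})$ gives an isomorphism
$\pi_1(\Conf_{n,\QQ})=\wh\Br_n\rtimes\Gal(\ol\QQ/\QQ)$, in which
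\begin{equation}\label{eq:IM}
\sigma(y_j)=y_j^{\kappa},\qquad
\sigma(\tau_j)=f(y_j,\tau_j^2)^{-1}\,\tau_j^{\kappa}\,f(y_j,\tau_j^2).
\end{equation}
Here $\kappa\in\wh\ZZ^*$ is the cyclotomic character of $\sigma$. The element $f$ lies in the closed commutator
subgroup of the free profinite group of rank $2$ and depends only on $\sigma$. The same formulas hold in
$\wh\Br_{1,n}\subset\wh\Br_{n+1}$. They show that all the $\sh_a$ commute with $\sigma$. The juxtaposition of braids
in a disc does not, which is the reason for introducing $A$.

\begin{Defi}
A {\em $\sigma$-structure} on $W$ is a sequence of automorphisms $F_n$ of the $L$-graded spaces $W^{\otimes n}$ such
that:
\begin{itemize}
\item[(F1)] $F_n\,b\,F_n^{-1}=\sigma(b)$ as operators, for $b\in\wh\Br_n$.
\item[(F2)] The map $(u_a)\mapsto(F_{a+n}u_aF_a^{-1})$ preserves $U_n$ for $n=0,1$.
\end{itemize}
\end{Defi}

Fix an isomorphism $\ol\QQ_\ell\simeq\CC$. In the definitions of $A$ and $N$, replace the bar resolutions by the
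completed bar resolutions of the profinite groups over $\ZZ_\ell$. This gives a quasi-isomorphic pair, because
braid groups and their subgroups of finite index are good in the sense of Serre and have finite classifying
spaces. The spaces $U_n$, $n\ge1$, are spanned by products of elements of $U_1$, so (F2) holds for all $n$. Hence
$\sigma$ and the $F_n$ define an automorphism $F$ of this pair.

\begin{thm}\label{thm:YD}
Suppose that $[G,G]$ is an $\ell$-group. Let $W$ be a Yetter--Drinfeld module with a $\sigma$-structure, and let
$e\in D$ be an idempotent fixed by $F$. Suppose that the eigenvalues of $F$ on $H_d(\Br_n,W^{\otimes n})$ have
modulus $\le q^{(n-d)/2}$. Then
\[
Z(x)=\sum_{\nu,n,d}(-1)^d\on{tr}\bigl(F\,|\,H_d(\Br_n,(eW^{\otimes n})_\nu)\bigr)\,x^\nu
\]
extends meromorphically to every polydisc $\{|x_j|<\varrho_j\}$ with $h(\varrho)<1$.
\end{thm}

\pf Let $\mu>0$ be irrational. By Theorem \ref{thm:E}(a) and Proposition \ref{prop:A}, we can apply Theorem
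\ref{thm:trace} to $(A,N)$. By Theorem \ref{thm:E}(b), the series $pZ$ converges for $|x_j|\le q^{-\mu/2}\varrho_j$.
Since $p(0)=1$, the series $Z$ converges near $0$ and is meromorphic in the interior of this polydisc. Now let
$\mu\to0$. \qed

\section{Hurwitz spaces and character sums}\label{sec:ar}

\paragraph{The trace formula.}
From now on $\ell\nmid q$; for abelian $G$ any such prime will do. Let $\sigma$ be a lift of the geometric Frobenius of
$\FF_q$ to a decomposition group. Let $\Lc$ be a lisse $\ol\QQ_\ell$-sheaf with finite monodromy on $\Conf_n$ over the
Witt ring of $\FF_q$, and let $V$ be its fiber at the base point. The space of ordered configurations has a smooth
compactification with a relative normal crossings divisor. So the cohomology of $\Lc$ is the same on the geometric
generic and special fibers, see \cite[\S7]{EVW}. The trace formula and Poincar\'e duality give
\begin{equation}\label{eq:GL}
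\sum_{z\in\Conf_n(\FF_q)}\on{tr}({\rm Frob}_z\,|\,\Lc)\,=\,q^n\sum_d(-1)^d\on{tr}\bigl(\sigma\,|\,H_d(\Br_n,V)\bigr).
\end{equation}
By Deligne's theorem \cite{De}, the eigenvalues of $\sigma$ on $H_d(\Br_n,V)$ have modulus $\le q^{-d/2}$.

\paragraph{Proof of Theorem \ref{thm:main}.}
Let $c=\bigsqcup c_j$. Let $W=\CC[c]$, with $G$ acting by conjugation and with $c_j$ placed in the $j$th basis degree
of $L$. Thus $h(x)=\sum|c_j|x_j$.

Let $\Phi_n\subset\Br_{n+1}$ be the free group on the loops
$\xi_j=\tau_n\cdots\tau_{j+1}\tau_j^2\tau_{j+1}^{-1}\cdots\tau_n^{-1}$, $1\le j\le n$, of the last strand. We have
$\xi_1\cdots\xi_n=y_{n+1}$. The subgroup $\wh\Br_n\rtimes\Gal(\ol\QQ/\QQ)$ of $\pi_1(\Conf_{n+1,\QQ})$ acts on
$\on{Hom}(\wh\Phi_n,G)=G^n$. Here $\tau_j$ acts by the braiding, and $\sigma$ acts by $\rho\mapsto\rho\circ\sigma^{-1}$.

At the base point the last root is a monomial, infinitely large compared to the other roots. So this subgroup is the
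section defined by the tangential point $t=\infty$. The subset $c^n\subset G^n$ is therefore the fiber of the Hurwitz
scheme of $G$-torsors on the punctured line with local monodromy in $c$, trivialized at that tangential point. All these
torsors are tame, so this scheme is finite \'etale over $\Conf_n$ over $\ZZ[1/|G|]$. Put $F_n=q^{n/2}\sigma$ on
$W^{\otimes n}=\CC[c^n]$. Then (F1) holds, and so does the bound on eigenvalues required in Theorem \ref{thm:YD}.

\begin{lem}
The operators $F_n$ satisfy (F2).
\end{lem}

\pf The permutation $\sigma$ of $c^a$ commutes with $G$. By \eqref{eq:IM} it raises the product of a tuple to a fixed
invertible power. This gives (F2) for $n=0$.

For $n=1$, write $\sigma'=\sigma^{-1}$, and let $\kappa,f$ refer to $\sigma'$. The inclusion $\iota:\Phi_a\to\Phi_{a+1}$,
$\xi_j\mapsto\xi_j$, is conjugation by $\tau_{a+1}$. Put $f_0=f(y_1,\tau_1^2)\in\wh\Br_{1,2}$. For $\xi\in\wh\Phi_a$ we get
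\[
\sigma'(\iota\xi)=u\,\iota(\sigma'\xi)\,u^{-1},\qquad
u=\sigma'(\tau_{a+1})\,\tau_{a+1}^{-1}=\sh_a\bigl(f_0^{-1}\,\tau_1^{\kappa-1}\cdot\tau_1f_0\tau_1^{-1}\bigr),
\]
and also $\sigma'(\xi_{a+1})=\sh_a(f_0^{-1}\tau_1^{2\kappa}f_0)$. In the pure braid group on the strands $0,1,2$, the
subgroup generated by $\tau_1^2$ and $y_2$ is normal with cyclic quotient. So its closure contains $f_0$,
$\tau_1f_0\tau_1^{-1}$ and $\tau_1^{\kappa-1}$. The map $\sh_a$ takes its two generators to $\xi_{a+1}$ and
$\xi_1\cdots\xi_{a+1}$. Hence $u$ and $\sigma'(\xi_{a+1})$ are profinite words in these two elements, independent of $a$.
It follows that for $v\in c^a$ and $g\in c$
\[
\sigma(v,g)=\bigl(g'\,\sigma(v)\,g'^{-1},\ g''\bigr),
\]
where $g'$ and $g''$ depend only on $g$ and on the product of $v$. So the conjugate of the operator $v\mapsto v\otimes g$
lies in $U_1$. These operators generate $U_1$ over $D$. \qed

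\vskip .2cm

Let $e\in D$ be the average over $G$ times the projector to the tuples with product in $c_\infty$. It is fixed by $F$. The
space $(eW^{\otimes n})_\nu$ corresponds to the cover $\Hc_\nu\to\Conf_n$ whose geometric points are the isomorphism
classes of $G$-torsors of degree $\nu$ with monodromy in $c_\infty$ at infinity. A class fixed by Frobenius comes from
exactly $|G|$ homomorphisms of the arithmetic fundamental group. So $|\Hc_\nu(\FF_q)|$ is the coefficient of $x^\nu$ in
$Z_G$. By \eqref{eq:GL}, $Z_G(x)=Z(q^{1/2}x)$, and Theorem \ref{thm:main} follows from Theorem \ref{thm:YD}. \qed

\paragraph{Proof of Corollary \ref{cor:malle}.}
The subgroups of $G$ satisfy the same hypothesis, and their domains of continuation are at least as large. So by M\"obius
inversion Theorem \ref{thm:main} holds for the sum over surjective $\rho$. Let $c_j$ be the set of elements of index
$j\ge1$, and substitute $x_j=z^j$. Let $c_\infty$ run over the sets of elements of index $i\ge0$, and add the resulting
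series with the factors $z^i$. We find that $\sum N(n)z^n$ is meromorphic for
$\sum_{g\ne1}|z|^{{\rm ind}(g)}<q^{-1/2}$. This open disc contains the closed disc of radius $(|G|q^{1/2})^{-1/a}$. Subtract
the polar parts at the finitely many poles in the latter, and apply Cauchy's estimate. \qed

\paragraph{Proof of Theorem \ref{thm:CL}.}
Let $G=\Delta\rtimes\{\pm1\}$, and let $c=c_\infty$ be the set of the $|\Delta|$ involutions. By class field theory, a
surjective $\rho$ of degree $n$ determines a field $K(\sqrt f)$ with $\deg f=n$ and a surjection from its class group to
$\Delta$. Each such pair arises from $|\Delta|$ homomorphisms, cf.\ \cite[\S8]{EVW}. So $\sum M_\Delta(n)x^n$ is meromorphic
for $|x|<(|\Delta|q^{1/2})^{-1}$, and the expansion follows as above.

For the last claim let $X_n\subset\Hc_n$ be the locus of connected covers, so that $M_\Delta(n)=2|X_n(\FF_q)|$. We use two
known facts, valid for large odd $n$. First, there is $\delta>0$ such that each geometric component of $X_n$ maps to $\Conf_n$
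by an isomorphism on rational homology in degrees $d\le\delta n$, see \cite{LL1}. Second, if $\ell\nmid q-1$, exactly one
component is defined over $\FF_q$, see \cite[\S8]{EVW}. So the degrees $d\le\delta n$ contribute $q^n-q^{n-1}$ to
$|X_n(\FF_q)|$. By Theorem \ref{thm:E}(c), the other degrees contribute at most
\[
C\,n^C\,q^n\sum_{d>\delta n}\bigl((|\Delta|+\eps')\,q^{-1/2}\bigr)^d .
\]
If $q>|\Delta|^2$ and $\eps'$ is small, this is $O(q^{(1-\delta')n})$ for some $\delta'>0$. Hence the terms of the expansion with
$|\alpha_i|\ge q$ add up to zero for odd $n$. \qed

\paragraph{Multiple Dirichlet series.}
Let $\omega$ be a character of $\FF_q^*$, of any order $m$, and let $B$ be an integral bilinear form on $\ZZ^r$. For each
$\gamma\in L\setminus0$ let $W_\gamma$ be a finite-dimensional super vector space with an even automorphism $\phi$ whose
eigenvalues have modulus $\le q^{(|\gamma|-1)/2}$. For a $0$-cycle $\bz=\sum\gamma_z\cdot z$ on $\ol\FF_q$ with coefficients in
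$L$, invariant under Frobenius, put
\[
a(\bz)=\omega\Bigl(\prod_{z\ne z'}(z'-z)^{B(\gamma_z,\gamma_{z'})}\Bigr)\prod_P\str\bigl(\phi^{\deg P}\,|\,W_{\gamma_P}\bigr).
\]
The second product is over the closed points in the support. This is twisted multiplicativity in the sense of \cite{Saw,SW}.

\begin{thm}\label{thm:MDS}
The series $\sum_\bz a(\bz)x^{\deg\bz}$ extends meromorphically to every polydisc $\{|x_j|<q^{-1/2}\varrho_j\}$ with
$\sum_\gamma\dim W_\gamma\,\varrho^\gamma<1$.
\end{thm}

\pf On ordered configurations of $n$ points labelled by $L\setminus0$, tensor the Kummer sheaf of the above product with the
constant super vector space $\bigotimes W_{\gamma_z}$. This descends to a sheaf on $\Conf_n$. The supertrace of Frobenius
composed with $\phi^{\otimes n}$ is the sum of $a(\bz)$ over the cycles with given support.

The fiber of this sheaf is $W^{\otimes n}$. A local system of rank one on a space of colored configurations is determined by its
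monodromies around the diagonals. So $\Br_n$ acts through the braiding
$v\otimes v'\mapsto\pm\zeta^{B(\gamma,\gamma')}v'\otimes v$, where $\zeta$ has order $m$ and the sign is the Koszul sign. This is
the braiding of a Yetter--Drinfeld module over the abelian group $(\ZZ/m)^r\times\ZZ/2$.

At the base point each $z_j-z_i$, $i<j$, has leading coefficient $1$. So $\sigma$ acts on
$W_{\gamma_1}\otimes\cdots\otimes W_{\gamma_n}$ by the sign $\prod_{i<j}\omega(-1)^{B(\gamma_j,\gamma_i)}$. Let $\phi'$ act on
$W_\gamma$ as $q^{1-|\gamma|/2}\phi$ times the parity, and put $F_n=\sigma\,\phi'^{\otimes n}$. Then (F1) holds. Adding a letter
changes the sign by a function of this letter and of the previous total degree modulo $m$, so (F2) holds. The eigenvalues of $\phi'$
have modulus $\le q^{1/2}$. So Theorem \ref{thm:YD} applies with $e=1$, and by \eqref{eq:GL} our series is $Z(q^{1/2}x)$. \qed

\begin{ex}
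Take $W_\gamma=\CC$ and $\phi=1$ for the basis vectors $\gamma$, and $W_\gamma=0$ otherwise. We get the sums of arbitrary products of
characters of discriminants and resultants over tuples of squarefree, pairwise coprime monic polynomials. Their generating series
are meromorphic for $\sum|x_j|<q^{-1/2}$.
\end{ex}

\end{document}
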